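\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\mQ}{\mathcal{Q}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{im}

\title{The Multicolor Ramsey Number of Odd Cycles\\ of Polynomial Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the conjecture of Bondy and Erd\H{o}s that the $c$-color Ramsey number of an odd cycle $C_\ell$ is $2^{c-1}(\ell-1)+1$ and prove it whenever $\ell$ is at least a fixed polynomial in $c$. It was previously known only beyond an ineffective threshold, and it is false when $\ell$ is too small compared to $c$. We also show that, in the same range, every extremal coloring consists of $2^{c-1}$ monochromatic cliques. The proof replaces the regularity method by a dimension count for subspaces built from anticommuting matrices.
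\end{abstract}

\section{Introduction}\label{sec:intro}

In 1973, Bondy and Erd\H{o}s~\cite{BE} described a $c$-coloring of the edges of the complete graph on $2^{c-1}(\ell-1)$ vertices with no monochromatic cycle of odd length $\ell$. The conjecture named after them says that, for $\ell\geq 5$, one further vertex forces such a cycle. Their coloring is a blow-up: $c-1$ colors form a pattern without short monochromatic odd cycles, and the last color fills in the parts. Whether the last color can be put to better use is also the question behind a conjecture of Kiem, Pokutta, and Spiegel~\cite{KPS}, according to which such blow-ups minimize the number of monochromatic triangles. For odd cycles the answer depends on how $\ell$ compares with $c$. Jenssen and Skokan~\cite{JS} proved the Bondy--Erd\H{o}s conjecture for every fixed $c$ and sufficiently large $\ell$, without an effective bound on how large, while Day and Johnson~\cite{DJ} disproved it for every fixed $\ell$ and sufficiently large $c$. We show that it already becomes true at a polynomial length.

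\begin{theorem}\label{thm:informal}
If $\ell$ is odd and at least a fixed polynomial in $c$, then every $c$-coloring of the complete graph on $2^{c-1}(\ell-1)+1$ vertices contains a monochromatic $C_\ell$, and every extremal coloring consists of $2^{c-1}$ monochromatic cliques of order $\ell-1$.
\end{theorem}

The quantitative version is Theorem~\ref{thm:main}. Its proof assigns to every vertex a subspace occupying a $2^{-c}$ fraction of a common space. The subspaces of two vertices are almost orthogonal unless the edge between them lies on a short monochromatic odd cycle, and edges of the latter kind are sparse when there is no monochromatic $C_\ell$.

The difficulty in this range is that the cycle is exponentially shorter than the number of vertices. Regularity is unavailable, the large color classes need only be locally bipartite, and discarding a polynomially small fraction of the vertices loses exponentially many cliques. We get around this by showing that the subspaces of certain large monochromatic cliques are \emph{linearly independent}, so that the dimension they leave over is known exactly. All remaining errors are then proportional to the number of vertices outside of these cliques, even if there is only one such vertex.

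Several ingredients have precedents. Tensor products of geometric representations of the color classes were used by Janzer and Yip~\cite{JY} to find short monochromatic odd cycles. Labeling vertices by subspaces is familiar from the fractional Haemers bound~\cite{BC}, and the passage from unit vectors to anticommuting matrices from Tsirelson's work~\cite{Tsirelson}. The weights in Section~\ref{sec:upper} are an analogue of the subcube profiles of Jenssen and Skokan~\cite{JS}. Absorbing vertices into near-cliques follows Keevash, Long, and Skokan~\cite{KLS}, and controlling cycle lengths through distances in a tree goes back to Bondy and Simonovits~\cite{BS}.

\paragraph{Outline} Section~\ref{sec:background} reviews the problem and states the result precisely. Subspace labels and the criterion for their independence are introduced in Section~\ref{sec:labels}, and Section~\ref{sec:cycles} describes the short odd cycles in a $C_\ell$-free graph. The two are combined into a stability argument in Section~\ref{sec:stability}, from which the theorem is deduced in Section~\ref{sec:proof}. We end with some open questions in Section~\ref{sec:discussion}.

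\section{The Ramsey Problem for Odd Cycles}\label{sec:background}

A \emph{$c$-coloring} assigns a color from $[c]=\{1,\dots,c\}$ to every edge of a complete graph, and $G_a$ denotes the graph of the edges of color $a$. The Ramsey number $R_c(C_\ell)$ is the least $n$ such that every $c$-coloring of $K_n$ contains a monochromatic cycle of length exactly $\ell$. Throughout, $\ell$ is odd. We write $v(H)$, $e(H)$, and $d(H)$ for the order, size, and average degree of a graph $H$.

\begin{lemma}\label{lem:blowup}
If $K_m$ has a $(c-1)$-coloring with no monochromatic odd cycle of length at most $\ell$, then $R_c(C_\ell)>m(\ell-1)$.
\end{lemma}
\begin{proof}
Replace every vertex by a clique of order $\ell-1$ in color $c$. A copy of $C_\ell$ in another color would project to a monochromatic closed walk of odd length $\ell$, which contains an odd cycle of length at most $\ell$.
\end{proof}

Since $K_{2^{c-1}}$ is a union of $c-1$ bipartite graphs, we obtain
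\begin{equation}\label{eq:BE}
R_c(C_\ell)\geq 2^{c-1}(\ell-1)+1,
\end{equation}
and the Bondy--Erd\H{o}s conjecture asks for equality. The same construction with $\ell=3$ and large parts shows that the density of monochromatic triangles can be as small as $(R_{c-1}(C_3)-1)^{-2}$. This is optimal for $c=3$ by Cummings et al.~\cite{Cummings} and for $c=4$ by Kiem, Pokutta, and Spiegel~\cite{KPS}, who conjecture it to be optimal for all $c\geq3$.

\subsection{Fixing the number of colors}

For two colors, equality in \eqref{eq:BE} holds for all odd $\ell\geq5$, see~\cite{BE,FS,Rosta}. For three colors it was established asymptotically by {\L}uczak~\cite{Luczak} and exactly for large $\ell$ by Kohayakawa, Simonovits, and Skokan~\cite{KSS}. {\L}uczak, Simonovits, and Skokan~\cite{LSS} showed that $R_c(C_\ell)\leq c2^c\ell+o(\ell)$ for every fixed $c$, before Jenssen and Skokan~\cite{JS} proved equality in \eqref{eq:BE} for every fixed $c$ and sufficiently large $\ell$. Their proof combines regularity with a compactness argument.

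\subsection{Increasing the number of colors}

The picture changes when $c$ is large. Erd\H{o}s and Graham~\cite{EG} asked for the least $g(k)$ such that every $k$-coloring of $K_{2^k+1}$ has a monochromatic odd cycle of length at most $g(k)$. By Lemma~\ref{lem:blowup}, equality in \eqref{eq:BE} fails whenever $\ell<g(c-1)$, and Day and Johnson~\cite{DJ} showed that $g(k)\geq 2^{\Omega(\sqrt{\log k})}$. In the other direction, Janzer and Yip~\cite{JY} obtained $g(k)=O(k^{3/2}2^{k/2})$, improving on Gir\~ao and Hunter~\cite{GH}. Any proof of the conjecture for subexponential $\ell$ therefore has to exclude colorings that these results leave open.

For fixed $\ell$, Steiner~\cite{Steiner} showed that $R_c(C_\ell)$ even grows superexponentially in $c$. Axenovich et al.~\cite{Axenovich} proved the upper bound $R_c(C_{2p+1})\leq(4p)^c c^{c/p}$, which was refined by Huang, Yang, and Chen~\cite{HYC}. When the length is polynomial in $c$, these bounds are of order $c^{\Theta(c)}$. We determine the exact value.

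\begin{theorem}\label{thm:main}
There is an absolute constant $K$ such that, for all $c\geq2$ and all odd $\ell\geq Kc^{202}$,
\[
R_c(C_\ell)=2^{c-1}(\ell-1)+1 .
\]
Moreover, the vertex set of any $c$-coloring of $K_{2^{c-1}(\ell-1)}$ without a monochromatic $C_\ell$ can be partitioned into $2^{c-1}$ monochromatic cliques of order $\ell-1$.
\end{theorem}

The following two assumptions are in force throughout Sections~\ref{sec:labels} to~\ref{sec:stability}.
\begin{itemize}\itemsep0em
\item[\textbf{A1}] We have $c\geq 2$ and $n\in\{2^{c-1}(\ell-1),\,2^{c-1}(\ell-1)+1\}$. The number $h=\lceil\log_2 n\rceil$ exceeds a sufficiently large absolute constant, and $\ell\geq h^{202}$.
\item[\textbf{A2}] We are given a $c$-coloring of the complete graph on a set $V$ of $n$ vertices with no monochromatic $C_\ell$.
\end{itemize}
Note that $c\leq h$. We fix the parameters
\[
\mu=h^{-7},\qquad \eps=h^{-15},\qquad r_1=h^{10},\qquad r_2=h^{15},\qquad \Lambda=h^{17},\qquad L_0=h^{51},\qquad \eta=10^{-6}.
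\]

\section{A formal introduction to subspace labels}\label{sec:labels}

If all color classes are bipartite, then recording the sides of each vertex places the vertices at distinct corners of $\{0,1\}^c$. This section provides a substitute for graphs that are only locally bipartite. The two sides become complementary subspaces, which may rotate slowly as one moves through the graph.

\subsection{Labels and their traces}

Fix Hermitian $M\times M$ matrices $\gamma_1,\dots,\gamma_{2n}$ with $\gamma_i\gamma_j+\gamma_j\gamma_i=2\delta_{ij}I$. Tensor products of Pauli matrices provide these for $M=2^n$. For $\xi\in\mathbb R^{2n}$ let $\gamma(\xi)=\sum_i\xi_i\gamma_i$, so that
\[
\gamma(\xi)^2=\|\xi\|^2I,\qquad \tr\gamma(\xi)=0,\qquad \tr\big(\gamma(\xi)\gamma(\xi')\big)=M\langle\xi,\xi'\rangle .
\]
For a unit vector $\xi$, the matrix $P(\xi)=(I+\gamma(\xi))/2$ is an orthogonal projection of rank $M/2$. We also put $P(*)=I$.

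\begin{definition}
A \emph{label} is a tuple $x=(x_1,\dots,x_c)$ whose entries are unit vectors in $\mathbb R^{2n}$ or the symbol $*$. Its projection is $P_x=P(x_1)\otimes\dots\otimes P(x_c)$. For $T\subseteq[c]$, we write $P_x^T$ for the projection obtained by replacing $x_a$ with $*$ for all $a\in T$, and we abbreviate $P_x^{\{b\}}$ to $P_x^b$.
\end{definition}

We use the normalized trace $\tau=(2/M)^c\tr$ on $(\mathbb C^M)^{\otimes c}$. Thus $\tau(I)=2^c$, and $\tau(P_x)=2^j$ if $x$ has $j$ stars. The number $\tau(P_xP_y)$ is a product over the colors, where color $a$ contributes $(1+\langle x_a,y_a\rangle)/2$ if both entries are vectors, $1$ if exactly one is, and $2$ otherwise. In particular, if $x_b$ and $y_b$ are vectors, then
\begin{equation}\label{eq:dropcolor}
\tau(P_xP_y)=\tfrac14\|x_b+y_b\|^2\,\tau(P_x^bP_y).
\end{equation}

Let $\mathbb E_T$ be the normalized partial trace over the factors in $T$, followed by tensoring with the identity on these factors. It is an average of unitary conjugations, so it increases neither the operator norm nor the Hilbert--Schmidt norm. We have
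\begin{equation}\label{eq:partialtrace}
P_x^T\preceq 2^{|T|}\,\mathbb E_T(P_x),
\end{equation}
with equality if $x$ has no star in $T$.

\subsection{A criterion for linear independence}

We need the following standard result on random partitions.

\begin{lemma}[Bartal~\cite{Bartal}]\label{lem:padded}
There is an absolute constant $K_0$ such that, for every metric space on $m\geq2$ points and every $t>0$, there is a random partition into parts of diameter at most $K_0t\log_2m$ in which the closed ball of radius $t$ around any given point lies in a single part with probability at least $1/2$.
\end{lemma}

\begin{proposition}\label{prop:independent}
Let $X$ be a family of at most $n$ labels. Suppose that for any two members $x,y$ there is a color $a$ such that $x_a$ and $y_a$ are vectors with $\|x_a+y_a\|\leq h^{-3}$. Then the subspaces $\im P_x$ are linearly independent, and the orthogonal projection $\Pi$ onto their sum satisfies
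\[
\tfrac34\,\Pi\preceq\sum_{x\in X}P_x\preceq\tfrac54\,\Pi .
\]
\end{proposition}
\begin{proof}
Let $\Sigma$ be the summation map $(\psi_x)\mapsto\sum_x\psi_x$ on the orthogonal direct sum of the spaces $\im P_x$, and let $\Psi=\sum_xP_x=\Sigma\Sigma^*$. It suffices to show that $\|\Sigma^*\Sigma-I\|\leq1/4$.

Fix a color $a$ and apply Lemma~\ref{lem:padded} with $t=h^{-3}$ to the set of all vectors $\pm x_a$. The parts have diameter at most $\rho=1/(24h)$. Let $\pi(x)\geq1/2$ be the probability that the ball of radius $t$ around $x_a$ lies in one part. Let $j$ range over all pairs consisting of a partition, of probability $w$ say, and one of its parts $C$, and fix a point $z_j\in C$. Put $\alpha_j(x)=\sqrt w/\pi(x)$ if the ball around $x_a$ lies in $C$, and $\beta_j(y)=\sqrt w$ if $-y_a\in C$. In all other cases, including that of a star, these numbers are zero. Then $\sum_j\alpha_j(x)^2\leq2$ and $\sum_j\beta_j(y)^2\leq1$. The kernel $\chi_a(x,y)=\sum_j\alpha_j(x)\beta_j(y)$ equals $1$ if $\|x_a+y_a\|\leq t$, and it vanishes for $x=y$ since $\rho<2$. Define
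\[
E_a(x,y)=\tfrac12\sum_j\alpha_j(x)\beta_j(y)\big(\gamma(x_a-z_j)+\gamma(y_a+z_j)\big)=\tfrac12\chi_a(x,y)\big(\gamma(x_a)+\gamma(y_a)\big),
\]
which is read as zero if either entry is a star. Since $P(\xi)\gamma(\xi)=\gamma(\xi)P(\xi)=P(\xi)$, we have
\begin{equation}\label{eq:cutoff}
P(x_a)E_a(x,y)P(y_a)=\chi_a(x,y)P(x_a)P(y_a).
\end{equation}
We can write $E_a(x,y)=\sum_iA_i(x)^*A'_i(y)$ by letting each $j$ contribute the two pairs
\[
\Big(\tfrac{\alpha_j(x)}{\sqrt{2\rho}}\,\gamma(x_a-z_j),\ \sqrt{\tfrac\rho2}\,\beta_j(y)I\Big)
\quad\text{and}\quad
\Big(\sqrt{\tfrac\rho2}\,\alpha_j(x)I,\ \tfrac{\beta_j(y)}{\sqrt{2\rho}}\,\gamma(y_a+z_j)\Big).
\]
As $\|x_a-z_j\|\leq\rho$ whenever $\alpha_j(x)\neq0$, and $\|y_a+z_j\|\leq\rho$ whenever $\beta_j(y)\neq0$, both $\sum_iA_i(x)^*A_i(x)$ and $\sum_iA'_i(y)^*A'_i(y)$ are at most $2\rho I$.

Now take any $\psi_x\in\im P_x$ with $\sum_x\|\psi_x\|^2=1$. By assumption, $\prod_a(1-\chi_a(x,y))$ is $1$ for $x=y$ and $0$ otherwise. Hence \eqref{eq:cutoff} gives
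\begin{equation}\label{eq:expansion}
1=\sum_{x,y}\Big\langle\psi_x,\bigotimes_a\big(I-E_a(x,y)\big)\psi_y\Big\rangle
=\sum_{T\subseteq[c]}(-1)^{|T|}\sum_{x,y}\langle\psi_x,E_T(x,y)\psi_y\rangle ,
\end{equation}
where $E_T(x,y)$ acts as $E_a(x,y)$ on the factors $a\in T$ and trivially on the others. The term $T=\emptyset$ is $\|\sum_x\psi_x\|^2$. For $T\neq\emptyset$, taking tensor products of the above decompositions gives $E_T(x,y)=\sum_{\mathbf i}A_{\mathbf i}(x)^*A'_{\mathbf i}(y)$, where all operators act only on the factors in $T$. The vector $A_{\mathbf i}(x)\psi_x$ therefore lies in $\im P_x^T$, and by \eqref{eq:partialtrace}
\[
\sum_{\mathbf i}\Big\|\sum_xA_{\mathbf i}(x)\psi_x\Big\|^2
\leq\Big\|\sum_xP_x^T\Big\|\sum_{\mathbf i,x}\|A_{\mathbf i}(x)\psi_x\|^2
\leq2^{|T|}\|\Psi\|\,(2\rho)^{|T|}.
\]
The same bound holds for $A'$. By the Cauchy--Schwarz inequality, the term of \eqref{eq:expansion} indexed by $T$ has absolute value at most $(4\rho)^{|T|}\|\Psi\|$. It follows that
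\[
\|\Sigma^*\Sigma-I\|\leq\big((1+4\rho)^c-1\big)\|\Psi\|\leq\tfrac15\|\Psi\| .
\]
Since $\|\Psi\|=\|\Sigma^*\Sigma\|$, this gives first $\|\Psi\|\leq5/4$ and then $\|\Sigma^*\Sigma-I\|\leq1/4$.
\end{proof}

\subsection{Labels from graphs of large odd girth}

\begin{lemma}\label{lem:vectors}
Let $B$ be a graph on $V$ with no odd cycle of length at most $2r_2$. There are unit vectors $\xi(u)\in\mathbb R^{2n}$ for $u\in V$ with the following properties.
\begin{itemize}\itemsep0em
\item[(i)] If $uv$ is an edge of $B$, then $\|\xi(u)+\xi(v)\|\leq6h^{-9}$.
\item[(ii)] If $u$ and $v$ are joined by an odd walk of length at most $8r_1+1$, then $\|\xi(u)+\xi(v)\|\leq h^{-3}$.
\item[(iii)] If $\langle\xi(u),\xi(v)\rangle>0$, then $u$ and $v$ are joined by an even walk of length at most $2r_2$.
\item[(iv)] If $\langle\xi(u),\xi(v)\rangle>1-\mu$, then $u$ and $v$ are joined by an even walk of length at most $2r_1$.
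\end{itemize}
\end{lemma}
\begin{proof}
Let $r\in\{r_1,r_2\}$ and $f(t)=n^{-t/r}-1/n$ for $0\leq t\leq r$. Define $\zeta(u)\in\mathbb R^V$ by letting its coordinate $z$ be $(-1)^tf(t)$ if $t=\dist(u,z)<r$, and zero otherwise. Note that $\|\zeta(u)\|\geq1-1/n$. Let $uv$ be an edge and suppose that the smaller of $\dist(u,z)$ and $\dist(v,z)$ is $t<r$. The other one is $t+1$, since $B$ has no closed walk of length $2t+1$. Hence
\[
|\zeta_z(u)+\zeta_z(v)|=f(t)-f(t+1)\leq\frac hr\Big(f(t)+\frac1n\Big),
\]
and so $\|\zeta(u)+\zeta(v)\|\leq(3h/r)\max(\|\zeta(u)\|,\|\zeta(v)\|)$. The unit vectors $\xi^r(u)=\zeta(u)/\|\zeta(u)\|$ therefore satisfy $\|\xi^r(u)+\xi^r(v)\|\leq6h/r$ on every edge. If $\langle\xi^r(u),\xi^r(v)\rangle>0$, then the distances from some $z$ to $u$ and $v$ are less than $r$ and have the same parity, giving an even walk of length at most $2r$.

Now let $\xi(u)=\big(\sqrt{1-\mu}\,\xi^{r_2}(u),\sqrt\mu\,\xi^{r_1}(u)\big)$. Properties (i), (iii), and (iv) follow at once. For (ii), the triangle inequality along the walk gives the bound $(8r_1+1)\,6h/r_2+2\sqrt\mu\leq h^{-3}$.
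\end{proof}

\section{Using short odd cycles in a color class}\label{sec:cycles}

For an edge $e$ of color $a$, let $\lambda(e)$ be the length of a shortest odd cycle of $G_a$ through $e$, or $\infty$ if there is none. Given a \emph{threshold} $L$, we split $G_a$ into the graph $S_a^L$ of edges with $\lambda(e)\leq L$ and the graph $B_a^L$ of edges with $\lambda(e)>L$. Lowering the threshold enlarges $B_a^L$.

\begin{lemma}\label{lem:basic}
\begin{itemize}\itemsep0em
\item[(i)] The graph $B_a^L$ has no odd cycle of length at most $L$, and two vertices joined by an even walk of length less than $L$ in $B_a^L$ are not adjacent in $G_a$.
\item[(ii)] If $e$ and $f$ lie on a common cycle of length at most $m$ in $G_a$, then $\lambda(f)\leq\lambda(e)+m$.
\end{itemize}
\end{lemma}
\begin{proof}
The first part of (i) holds by definition. An edge closing the even walk would give an odd cycle of length at most $L$ with at most one edge outside of $B_a^L$, which is impossible. For (ii), the union of the given cycle and a shortest odd cycle through $e$ is $2$-connected and not bipartite. In such a graph every edge lies on an odd cycle.
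\end{proof}

\subsection{Edges on short odd cycles are sparse}

We start by setting aside a set of vertices through which all others can be connected.

\begin{lemma}\label{lem:connector}
Let $0<\delta<1/4$ and let $H$ be a graph on at most $n$ vertices with $d(H)\geq8/\delta^2$. There are a subgraph $H'$ with $d(H')\geq(1-4\delta)d(H)$ and a set $W\subseteq V(H)\setminus V(H')$ such that any two vertices of $H'$ are joined in $H$ by a path of length at most $14h/\delta$ whose interior lies in $W$.
\end{lemma}
\begin{proof}
By passing to a subgraph, we may assume that $\rho=e(H)/v(H)\geq4/\delta^2$ is maximal among all subgraphs of $H$. Every vertex set $A$ is then incident with at least $\rho|A|$ edges, and in particular all degrees are at least $\rho$. Write $\vol(A)$ for the sum of the degrees in $A$ and $\partial A$ for the number of edges leaving $A$.

Start with $A_0=\{v_0\}$ for any vertex $v_0$, and suppose that $\partial A_i>\delta\vol(A_i)$. Let $W_i$ contain each vertex of $A_i$ independently with probability $1/\rho$, and put $A_{i+1}=A_i\cup N(W_i)$. A vertex $v\notin A_i$ with $t$ neighbors in $A_i$ is added with probability at least $\frac12\min(1,t/\rho)$, so it contributes at least $t/2$ to the expected volume of $A_{i+1}\setminus A_i$. This expectation thus exceeds $\frac\delta2\vol(A_i)$, while $W_i$ has expected volume $\vol(A_i)/\rho$. We can therefore choose $W_i$ such that
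\[
\vol(A_{i+1}\setminus A_i)\geq\frac\delta4\vol(A_i)+\frac{\delta\rho}4\vol(W_i).
\]
Volumes are at most $n^2$, so after at most $7h/\delta$ steps we reach a set $A$ with $\partial A\leq\delta\vol(A)$. The set $W=\bigcup_iW_i$ contains $v_0$ and satisfies $\vol(W)\leq4\vol(A)/(\delta\rho)\leq\delta\vol(A)$. Every vertex of $A$ reaches $v_0$ through $W$ in at most $7h/\delta$ steps. If $e^*\geq\rho|A|$ is the number of edges incident with $A$, then $\vol(A)\leq2e^*$, and $H'=H[A\setminus W]$ has at least $e^*-\partial A-\vol(W)\geq(1-4\delta)\rho|A|$ edges.
\end{proof}

We will use the theorem of Erd\H{o}s and Gallai~\cite{ErdosGallai} that a graph with no path on $m$ vertices has average degree at most $m-2$.

\begin{proposition}\label{prop:sparse}
Every subgraph $H$ of $S_a^{L_0}$ with $d(H)\geq\ell/2$ has a subgraph $H'$ with $d(H')\geq(1-\eps)d(H)$ that contains no path on $\ell$ vertices. In particular, every subgraph of $S_a^{L_0}$ has average degree at most $(1+2\eps)\ell$.
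\end{proposition}
\begin{proof}
Let $\delta=\eps/(16L_0)$ and $s=14h/\delta=224h^{67}$. Applying Lemma~\ref{lem:connector} successively $L_0+1$ times gives a subgraph $H^*$ with $d(H^*)\geq(1-\eps/2)d(H)$ and $L_0+1$ pairwise disjoint sets outside of $V(H^*)$, through each of which any two vertices of $H^*$ are joined by a path of length at most $s$. Pick an edge $xx'$ of $H^*$ and an odd cycle $Z$ of $G_a$ through it of length at most $L_0$. Three of the sets, say $W_1,W_2,W_3$, avoid $Z$.

For each vertex $v$ of $H^*-V(Z)$ fix a path from $x$ to $v$ through $W_1$, and let $f(v)\leq s$ be its length. Classify the edges $uv$ of $H^*-V(Z)$ by the set $\{f(u),f(v)\}$. One class has average degree at least $\ell/(3s^2)>4s$, so it contains a path $v_0v_1\dots v_t$ of length $t=3s+L_0$. The value $f(v_{2j})$ does not depend on $j$. Let $H'$ be obtained from $H^*$ by deleting the vertices of this path and of $Z$. At most $6s$ vertices are deleted, so $d(H')\geq d(H^*)-12s\geq(1-\eps)d(H)$.

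Suppose that $H'$ contains a path on $\ell$ vertices, and let $u_1\dots u_m$ be a subpath with $m=\ell-t$. For $0\leq 2j\leq t$ we obtain a cycle of $G_a$ as follows. Go from $x$ to $v_{2j}$ through $W_1$, follow the first path back to $v_0$, go to $u_1$ through $W_2$, follow the second path to $u_m$, go to $x'$ through $W_3$, and return to $x$ along either of the two arcs of $Z$. For $j=0$ the length lies between $\ell-t$ and $\ell$, and the choice of the arc determines its parity. Increasing $j$ by one adds two to the length. One of these cycles therefore has length $\ell$, contradicting \textbf{A2}.
\end{proof}

\subsection{Almost complete subgraphs}

A \emph{near-clique} of color $a$ is a set $Q$ of $\lceil0.99\ell\rceil$ vertices such that $G_a[Q]$ has minimum degree at least $0.98\ell$.

\begin{lemma}\label{lem:absorb}
For every near-clique $Q$ of color $a$ there are sets $Q^-\subseteq Q\subseteq Q^+$ with $|Q^-|\geq0.97\ell$ and $|Q^+|\leq\ell-1$ such that every vertex outside of $Q^+$ sends at most one edge of color $a$ to $Q^-$.
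\end{lemma}
\begin{proof}
Take a maximal family of vertex-disjoint paths $quq'$ in $G_a$ with $q,q'\in Q$ and $u\notin Q$. Suppose that it has at least $\ell-|Q|$ members, and keep exactly that many. Divide $Q$ into the pairs $\{q,q'\}$ and singletons, and call two of these groups adjacent if all edges between them have color $a$. Each group is adjacent to all but at most $0.02\ell$ others, so by Dirac's theorem~\cite{Dirac} there is a Hamilton cycle on the groups. It expands to a cycle of length $\ell$ in $G_a$, a contradiction. The family thus has at most $\ell-1-|Q|$ members. Obtain $Q^+$ from $Q$ by adding their middle vertices, and $Q^-$ by removing their ends.
\end{proof}

We fix such sets $Q^-$ and $Q^+$ for every near-clique. Note that $|Q^+\setminus Q|\leq0.01\ell$.

\begin{lemma}\label{lem:twocolors}
If all edges inside a set $X$ lie in $S_a^{L_0}\cup S_b^{L_0}$, then $|X|<(2-\eta)\ell$.
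\end{lemma}
\begin{proof}
First let $H$ be any subgraph of $S_a^{L_0}$ or $S_b^{L_0}$ with $v(H)\leq2\ell$ and $d(H)\geq0.9\ell$. Take $H'$ as in Proposition~\ref{prop:sparse} and repeatedly delete vertices of degree less than $\ell/2$. If nothing remained, we would have $e(H')\leq\ell v(H')/2-\ell^2/8$ and hence $d(H')\leq7\ell/8$, which is false. A connected graph of order $m$ and minimum degree $k$ contains a path on $\min(2k+1,m)$ vertices~\cite{Dirac}, so every remaining component has fewer than $\ell$ vertices. Let $H''$ be one of them. As its minimum degree is at least $\ell/2$, it is not bipartite, and so neither is $H$. Since the other vertices account for at most $\ell/2$ edges each, we also have
\begin{equation}\label{eq:component}
e(H'')\geq e(H')-\tfrac\ell2\big(v(H')-v(H'')\big).
\end{equation}

Now suppose that $|X|=\lceil(2-\eta)\ell\rceil$. One of the two colors, say $a$, has average degree at least $(1-\eta)\ell$ on $X$. For this graph $d(H')\geq(1-2\eta)\ell$, and \eqref{eq:component} gives $e(H'')\geq\ell m/2-2\eta\ell^2$, where $\ell/2<m=v(H'')<\ell$. Hence $m\geq(1-8\eta)\ell$, and $H''$ has at most $2\eta\ell^2$ non-edges. At most $800\eta\ell$ of its vertices have more than $0.005\ell$ non-neighbors, and among the others we find a near-clique $Q$ of color $a$. By Lemma~\ref{lem:absorb}, the edges of color $b$ between $Q^-$ and $X\setminus Q^+$ form a bipartite graph of average degree at least $0.96\ell$. This contradicts the previous paragraph.
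\end{proof}

\subsection{Separating the two kinds of edges}

\begin{lemma}\label{lem:special}
Let $F$ be a subgraph of $S_a^{L-\Lambda}$ of minimum degree at least $D\geq1$. At most $8v(F)/D$ vertices of $F$ are at distance at most $4r_2$ in $B_a^L$ from another vertex of $F$.
\end{lemma}
\begin{proof}
Let $\mathcal M$ be a maximal family of disjoint pairs of vertices of $F$ at distance at most $8r_2$ in $B_a^L$. An uncovered vertex of the kind to be counted is within distance $4r_2$ of a covered vertex, and no two uncovered vertices are within that distance of the same one. It therefore suffices to show that $|\mathcal M|\leq2v(F)/D$.

Take a maximal family of disjoint closed neighborhoods in $F$ and attach every other vertex to one in which it has a neighbor. This partitions $V(F)$ into at most $v(F)/D$ parts, each inducing a graph of diameter at most $4$. View $\mathcal M$ as a multigraph on the parts. If $|\mathcal M|>2v(F)/D$, then it has a subgraph of minimum degree at least $3$ and hence a cycle of length at most $2h+2$, possibly a loop or a double edge. This cycle enters and leaves each of its parts at two distinct vertices. Join these by a shortest path of $F$ inside the part, and replace the pairs of $\mathcal M$ by shortest paths in $B_a^L$. The result is a closed walk of length at most $(2h+2)(8r_2+4)\leq\Lambda$ whose edges from $F$ are used once each and form a non-empty forest. Any such edge $e$ lies on a cycle within the walk, and this cycle must contain an edge $f$ of $B_a^L$. Lemma~\ref{lem:basic}(ii) gives $\lambda(f)\leq\lambda(e)+\Lambda\leq L$, a contradiction.
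\end{proof}

\section{Stability results from a dimension count}\label{sec:stability}

We now single out the cliques that behave like the parts of a blow-up and show that, together with their absorbed vertices, they cover $V$. If some vertices were left over, their subspaces would have to share the dimension not used by the cliques. This forces a large overlap (Section~\ref{sec:lower}), which is incompatible with the absence of further cliques (Section~\ref{sec:upper}).

\subsection{Definition and properties of blocks}

\begin{definition}
Let $L\geq L_0/2$. An \emph{$L$-block} of color $a$ is a set $Q$ of $\lceil0.99\ell\rceil$ vertices any two of which are joined, for every color $b\neq a$, by an even walk of length at most $4r_1$ in $B_b^L$.
\end{definition}

By Lemma~\ref{lem:basic}(i), a block of color $a$ is a clique in $G_a$, so that $Q^-$ and $Q^+$ are defined. An $L$-block remains a block at every lower threshold.

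\begin{lemma}\label{lem:blocks}
Let $Q$ be an $L$-block of color $a$.
\begin{itemize}\itemsep0em
\item[(i)] If $u\notin Q^+$, then for all but at most $c$ vertices $q\in Q^-$ the edge $uq$ lies in $B_b^{L-\Lambda}$ for some $b\neq a$.
\item[(ii)] If $Q'$ is an $L$-block of color $a'$ that is disjoint from $Q$, then some edge between $Q$ and $Q'$ lies in $B_b^{L-\Lambda}$ for some $b\notin\{a,a'\}$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that $u\notin Q$ sends two edges $uq$ and $uq'$ of the same color $b\neq a$ to $Q$. Take a path from $q$ to $q'$ in $B_b^L$ of length at most $4r_1$. Either $uq$ belongs to this path, or it lies on a cycle of length at most $4r_1+2$ together with an edge of the path. In both cases $uq\in B_b^{L-\Lambda}$ by Lemma~\ref{lem:basic}(ii). Together with Lemma~\ref{lem:absorb}, this shows that each color contributes at most one exception in (i).

For (ii), the sets $Q^-\setminus (Q')^+$ and $(Q')^-\setminus Q^+$ have at least $0.96\ell$ vertices each, and by Lemma~\ref{lem:absorb} at most $2\ell$ of the edges between them have color $a$ or $a'$. Some vertex of $Q'$ thus sends two edges of a common color $b\notin\{a,a'\}$ to $Q$, and the previous paragraph applies.
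\end{proof}

\subsection{Choosing the threshold and the labels}\label{sec:setup}

Let $L_j=L_0-jh^{34}$ for $0\leq j\leq h^{16}+1$, and note that $L_j\geq L_0/2$. We construct nested families $\mQ_0\subseteq\mQ_1\subseteq\cdots$ of blocks. To obtain $\mQ_j$, start with $\mQ_{j-1}$, or with the empty family if $j=0$, and keep adding $L_j$-blocks that avoid the sets $Q^+$ of all blocks chosen so far, for as long as possible. The members of $\mQ_j$ are pairwise disjoint $L_j$-blocks, and
\[
U_j=V\setminus\bigcup_{Q\in\mQ_j}Q^+
\]
contains no $L_j$-block. Since $(1-\eps)^{h^{16}}n<1$, there is some $j\leq h^{16}$ with $|U_{j+1}|\geq(1-\eps)|U_j|$. We fix it and write $\mQ=\mQ_j$ and $U=U_j$.

By Proposition~\ref{prop:sparse}, at most $c\ell|U|$ edges inside $U$ have $\lambda(e)\leq L_0$. We can therefore fix $L=L_j-i\Lambda$ with $1\leq i\leq h^{17}$ such that
\begin{equation}\label{eq:borderline}
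\text{at most $\eps\ell|U|$ edges inside $U$ satisfy $L-\Lambda<\lambda(e)\leq L$.}
\end{equation}
As $L_{j+1}\leq L\leq L_j-\Lambda$, the set $U_{j+1}$ contains no $L$-block, and the edges that Lemma~\ref{lem:blocks} provides for the members of $\mQ$ lie in the graphs $B_b^L$.

Apply Lemma~\ref{lem:vectors} to each $B_a^L$ to obtain vectors $\xi_a(u)$, and let $P_u$ be the projection of the label $(\xi_1(u),\dots,\xi_c(u))$. By \eqref{eq:dropcolor} and Lemma~\ref{lem:vectors}(i), every edge $uv$ of $B_b^L$ satisfies
\begin{equation}\label{eq:smalledge}
\tau(P_uP_v^T)\leq9h^{-18}\,\tau(P_u^bP_v^T)\qquad\text{for all }T\subseteq[c]\setminus\{b\}.
\end{equation}
For a vertex $q$ of a block of color $a$ in $\mQ$ we write $\widehat P_q=P_q^a$, so that $\tau(\widehat P_q)=2$. A \emph{transversal} is a choice of one vertex $q(Q)\in Q^-$ for every $Q\in\mQ$. Given a transversal, let $\Pi$ be the orthogonal projection onto the sum of the spaces $\im\widehat P_{q(Q)}$.

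\begin{claim}\label{claim:transversal}
Every transversal satisfies $\tau(\Pi)=2|\mQ|$ and $\frac34\Pi\preceq\sum_Q\widehat P_{q(Q)}\preceq\frac54\Pi$. In particular, $|\mQ|\leq2^{c-1}$.
\end{claim}
\begin{proof}
By Lemma~\ref{lem:blocks}(ii), the vertices chosen from two blocks are joined by an odd walk of length at most $8r_1+1$ in some $B_b^L$, where $b$ is the color of neither block. The claim follows from Lemma~\ref{lem:vectors}(ii) and Proposition~\ref{prop:independent}.
\end{proof}

\begin{claim}\label{claim:outside}
For every $u\in V$, a uniformly random transversal satisfies
\[
\mathbb E\sum_{Q\in\mQ:\ u\notin Q^+}\tau\big(P_u\widehat P_{q(Q)}\big)\leq\eps/2 .
\]
\end{claim}
\begin{proof}
Consider the blocks for which $uq(Q)$ lies in $B_b^L$ for some $b$ other than the color of $Q$. By \eqref{eq:smalledge} and Claim~\ref{claim:transversal}, they contribute at most $\sum_b9h^{-18}\cdot\frac54\tau(P_u^b)\leq23h^{-17}$. By Lemma~\ref{lem:blocks}(i), any given block with $u\notin Q^+$ is not of this kind with probability at most $c/(0.97\ell)$. The expected contribution of the remaining blocks is thus at most
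\[
\frac c{0.97\ell}\sum_{Q\in\mQ}\max_{q\in Q^-}\tau(P_u\widehat P_q)\leq\frac c{0.97\ell}\cdot\frac54,
\]
where we applied Claim~\ref{claim:transversal} to a transversal attaining the maxima.
\end{proof}

\subsection{A lower bound on the overlap}\label{sec:lower}

For the remainder of this section, suppose that $U\neq\emptyset$. For $u,v\in U$ write
\[
p_{uv}=\tau(P_uP_v)=\prod_{a\in[c]}\frac{1+\langle\xi_a(u),\xi_a(v)\rangle}2\in[0,1].
\]
Let $D=\eps\ell/c$ and obtain $F_a$ from $S_a^{L-\Lambda}[U]$ by repeatedly deleting vertices of degree less than $D$. Put $J(u)=\{a\in[c]\mid u\in V(F_a)\}$. Call $u$ \emph{special} if, for some $a\in J(u)$, it is within distance $4r_2$ in $B_a^L$ of another vertex of $F_a$. By Lemma~\ref{lem:special} there are at most $8c|U|/D\leq\eps|U|$ special vertices. The set $Y_0$ of non-special vertices in $U_{j+1}$ therefore satisfies $|Y_0|\geq(1-2\eps)|U|$.

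A pair $uv$ inside $Y_0$ is \emph{good} if it is an edge of some $F_a$ and if, for every $b\in J(u)\cup J(v)$, the distance between $u$ and $v$ in $B_b^L$ exceeds $2r_2$. For $Y\subseteq Y_0$, let $w(Y)$ be the sum of $p_{uv}$ over all \emph{ordered} good pairs in $Y$.

\begin{claim}\label{claim:lower}
If $Y\subseteq Y_0$ and $|Y|\geq(1-x)|U|$, then $w(Y)\geq(1-2x-20\eps)\,\frac\ell2|U|$.
\end{claim}
\begin{proof}
We may assume that $0\leq x<1/2$. By Claims~\ref{claim:transversal} and~\ref{claim:outside}, some transversal satisfies $\sum_{u\in U}\tau(P_u\Pi)\leq\eps|U|$. The dimension it leaves over is controlled by
\[
|U|\geq n-|\mQ|(\ell-1)\geq(\ell-1)\big(2^{c-1}-|\mQ|\big)=\frac{\ell-1}2\,\tau(I-\Pi).
\]
With $\Phi=\sum_{u\in Y}P_u$, the Cauchy--Schwarz inequality gives
\[
\big(|Y|-\eps|U|\big)^2\leq\tau\big((I-\Pi)\Phi\big)^2\leq\tau(I-\Pi)\,\tau(\Phi^2)\leq\frac{2|U|}{\ell-1}\,\tau(\Phi^2),
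\]
and hence $\sum_{u,v\in Y}p_{uv}=\tau(\Phi^2)\geq(1-2x-3\eps)\frac\ell2|U|$.

It remains to remove the terms that do not come from good pairs. By \eqref{eq:smalledge} and \eqref{eq:partialtrace}, the edges of the graphs $B_b^L$ contribute at most
\[
9h^{-18}\sum_b2\,\tau\big(\mathbb E_{\{b\}}(\Phi)\,\Phi\big)\leq18h^{-17}\tau(\Phi^2)\leq\eps\,\tau(\Phi^2).
\]
The diagonal contributes at most $|U|\leq\eps\frac\ell2|U|$. By \eqref{eq:borderline}, at most $\eps\ell|U|+cD|U|=2\eps\ell|U|$ edges inside $U$ lie in some $S_a^L$ but not in $F_a$. Finally, for every vertex $v$ and color $b$, at most one non-special vertex of $F_b$ is within distance $2r_2$ of $v$ in $B_b^L$. The distance condition thus fails for at most $c|U|\leq\eps\ell|U|$ pairs. These last two kinds of pairs, counted in both orders, contribute at most $12\eps\frac\ell2|U|$, and the claim follows.
\end{proof}

\subsection{An upper bound on the overlap}\label{sec:upper}

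A good pair $uv$ is \emph{tight} if one of $J(u)$ and $J(v)$ contains the other and if, for every $b\notin J(u)\cup J(v)$, the two vertices are joined by an even walk of length at most $2r_1$ in $B_b^L$. By Lemma~\ref{lem:vectors}(iii), each color in $J(u)\cup J(v)$ contributes a factor of at most $1/2$ to $p_{uv}$ when $uv$ is good. Using also Lemma~\ref{lem:vectors}(iv), every good pair satisfies
\begin{equation}\label{eq:weights}
p_{uv}\leq2^{-\max(|J(u)|,|J(v)|)}\cdot
\begin{cases}1&\text{if $uv$ is tight,}\\ 1-\mu/2&\text{otherwise.}\end{cases}
\end{equation}

\begin{claim}\label{claim:tight}
Let $u\in Y_0$ and let $X$ be the set of all $v$ such that $uv$ is tight and $|J(v)|=|J(u)|$. If $|J(u)|=1$, then $|X|<0.99\ell$. If $|J(u)|=2$, then $|X|<(2-\eta)\ell$.
\end{claim}
\begin{proof}
Every $v\in X$ has $J(v)=J(u)$, and for each color outside of $J(u)$ any two vertices of $X$ are joined by an even walk of length at most $4r_1$ in the corresponding graph $B^L$. If $|J(u)|=1$ and $|X|\geq0.99\ell$, then $X\subseteq U_{j+1}$ contains an $L$-block, which is impossible. If $J(u)=\{a,b\}$, then by Lemma~\ref{lem:basic}(i) all edges inside $X$ have color $a$ or $b$. None of them lies in $B_a^L$ or $B_b^L$, since $X$ consists of non-special vertices of both $F_a$ and $F_b$. Lemma~\ref{lem:twocolors} now applies.
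\end{proof}

\begin{proposition}\label{prop:cover}
The set $U$ is empty.
\end{proposition}
\begin{proof}
Suppose not. Let $n_i$ be the number of vertices $u\in Y_0$ with $|J(u)|=i$, and let $Y_{\leq i}$ be the set of those with $|J(u)|\leq i$. Both ends of a good pair of color $a$ have $a$ in their set $J$. Applying Proposition~\ref{prop:sparse} to each color, any $Y\subseteq Y_0$ therefore contains at most
\begin{equation}\label{eq:count}
(1+2\eps)\,\ell\sum_{u\in Y}|J(u)|
\end{equation}
ordered good pairs. The power of two in \eqref{eq:weights} equals the sum of $2^{-i-1}$ over all $i\geq1$ for which $u,v\in Y_{\leq i}$. We bound the pairs in each $Y_{\leq i}$ by \eqref{eq:count}. For $i=1$ we use in addition that at most $0.99\ell n_1$ ordered pairs are tight, by Claim~\ref{claim:tight}. This gives
\[
w(Y_0)\leq(1+2\eps)\,\ell\sum_ii2^{-i}n_i-\frac\mu{800}\,\ell n_1
\leq\frac\ell2\Big((1+2\eps)|U|-\frac\mu{400}\big(|Y_0|-n_2\big)\Big),
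\]
because $i2^{-i}$ equals $1/2$ for $i\in\{1,2\}$ and is at most $3/8$ otherwise. Claim~\ref{claim:lower} with $x=2\eps$ gives $w(Y_0)\geq(1-24\eps)\frac\ell2|U|$, so $|Y_0|-n_2\leq10400\,\eps|U|/\mu$.

The set $Y=\{u\in Y_0\mid|J(u)|=2\}$ thus has at least $(1-11000\,\eps/\mu)|U|$ vertices, and a second application of Claim~\ref{claim:lower} yields
\[
w(Y)\geq\Big(1-23000\,\frac\eps\mu\Big)\frac\ell2|U|.
\]
On the other hand, \eqref{eq:weights}, \eqref{eq:count}, and the second part of Claim~\ref{claim:tight} give
\[
w(Y)\leq\frac14\Big(\Big(1-\frac\mu2\Big)(1+2\eps)\,2\ell+\frac\mu2(2-\eta)\ell\Big)|Y|
\leq\Big(1+2\eps-\frac{\eta\mu}4\Big)\frac\ell2|U|.
\]
Since $\eps/\mu=\mu/h$ and $h$ is large, these two bounds are incompatible.
\end{proof}

\section{Proof of the main statement}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound is \eqref{eq:BE}. Let $n$ be $2^{c-1}(\ell-1)$ or $2^{c-1}(\ell-1)+1$ and consider a $c$-coloring of $K_n$ with no monochromatic $C_\ell$. We have $\log_2\ell\leq h\leq c+\log_2\ell$, so \textbf{A1} follows from $\ell\geq Kc^{202}$ once $K$ is large enough. With the notation of Section~\ref{sec:setup}, Proposition~\ref{prop:cover}, Lemma~\ref{lem:absorb}, and Claim~\ref{claim:transversal} give
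\[
n\leq\sum_{Q\in\mQ}|Q^+|\leq|\mQ|(\ell-1)\leq2^{c-1}(\ell-1).
\]
This rules out the larger value of $n$ and determines the Ramsey number.

For the smaller value, equality holds throughout. Hence $|\mQ|=2^{c-1}$, the sets $Q^+$ partition $V$ into parts of size $\ell-1$, and $\Pi=I$ for every transversal. Let $Q\in\mQ$ have color $a$ and let $u\in Q^+$. By Claims~\ref{claim:transversal} and~\ref{claim:outside}, some $q\in Q^-$ satisfies $\tau(P_u\widehat P_q)\geq3/4-\eps/2>1/2$. As this trace is a product of factors in $[0,1]$, we get $\langle\xi_b(u),\xi_b(q)\rangle>0$ for every $b\neq a$. By Lemma~\ref{lem:vectors}(iii), any two vertices of $Q^+$ are therefore joined by an even walk of length at most $4r_2+4r_1<L$ in $B_b^L$. Lemma~\ref{lem:basic}(i) now shows that all edges inside $Q^+$ have color $a$.
\end{proof}

\section{Discussion and Outlook}\label{sec:discussion}

Let $\ell_0(c)$ be the least odd integer from which on \eqref{eq:BE} is an equality. Theorem~\ref{thm:main} and the construction of Day and Johnson~\cite{DJ} give
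\[
2^{\Omega(\sqrt{\log c})}\leq\ell_0(c)\leq O(c^{202}).
\]
We have not tried to optimize the exponent. Most of it comes from the range of thresholds needed in Section~\ref{sec:setup} and from the crude way in which Proposition~\ref{prop:sparse} adjusts the length of a cycle. The lower bound comes from Lemma~\ref{lem:blowup}, that is from $\ell_0(c)\geq g(c-1)$, and it would be interesting to know whether this is essentially the only obstruction.

\begin{problem}
Is $\ell_0(c)=O(g(c))$?
\end{problem}

Finally, our result does not settle the conjecture of Kiem, Pokutta, and Spiegel~\cite{KPS} on monochromatic triangles, and we do not expect the method to do so. Proposition~\ref{prop:independent} needs the color classes to look bipartite within a large radius. Triangle-free graphs have no such property, and for them even the optimal pattern in Lemma~\ref{lem:blowup} is unknown beyond three colors.

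\end{document}
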